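\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\del}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\gE}{g_{\text{Eucl}}}
\newcommand{\miso}{m_{\rm iso}}
\newcommand{\madm}{m_{\rm ADM}}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[2]{\par\vskip.15cm\noindent{\bf #1. \sl #2.}}

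\title{\textbf{Finite mass implies asymptotic flatness\\ in dimension three}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that, in dimension three, asymptotic flatness is a \emph{consequence} of the finiteness of the mass. We consider a complete manifold with nonnegative scalar curvature and the topology of an exterior region, for instance $\R^3$, and we make \emph{no assumption} on its geometry at infinity. We show that Huisken's isoperimetric mass is finite if and only if, outside a set of finite capacity, there are coordinates in which the scalar curvature is integrable and the metric has the integral decay $g-\gE\in\dot H^1$. The ADM mass then exists in every such chart and equals the isoperimetric mass. It is nonnegative and vanishes only for Euclidean space. Under bounded geometry the exceptional set is compact, so the manifold has a standard asymptotically flat end; in general it need not be compact. The proof rests on estimates for the Green function that are \emph{uniform in the pole}, and on a Poincar\'e property derived from almost sharp isoperimetry. Harmonic coordinates are obtained by sending three poles to infinity.
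\end{abstract}

{\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

\subsection{Purpose of this paper}
The positive mass theorem~\cite{SchoenYau,Witten} concerns manifolds that come with a chart at infinity in which the metric approaches the Euclidean one. The chart is needed to write down the ADM mass~\cite{ADM}, and some decay is needed for this number to be independent of the chart. Bartnik~\cite{Bartnik} and Chru\'sciel~\cite{Chrusciel} located the threshold at the rate $r^{-1/2}$. LeFloch~\cite{LeFloch} recently replaced the pointwise rate by the integral condition $g-\gE\in\dot H^1$, under which he established existence and invariance of the mass and, for a class of locally rough metrics, its positivity.

This integral condition has the form of a finite energy condition, which suggests a basic question. Is asymptotic flatness an additional hypothesis, or is it simply what finite mass looks like? The question has a precise meaning, because Huisken's isoperimetric mass~\cite{Huisken} is defined on every noncompact three-manifold without any chart.

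We answer it for smooth metrics of nonnegative scalar curvature on exterior regions. If the isoperimetric mass is finite, then a chart at infinity exists and the metric decays in it in the $\dot H^1$ sense. We do not assume that the metric converges at infinity, or that it is comparable to the Euclidean metric. Nor do we assume any bound on volume growth, Ricci curvature or the Sobolev constant. The converse also holds, and the two masses agree. Integral decay is therefore both necessary and sufficient for finite mass, once a set of finite capacity is discarded.

\subsection{The asymptotic class and the main theorem}
\paragraph{The isoperimetric mass.}
Throughout, $(M,g)$ is a smooth, complete, connected, noncompact three-manifold whose boundary is compact and possibly empty. We write $|E|$ for the volume of a set, $\Per(E)$ for its perimeter in the interior of $M$, and $R_g$ for the scalar curvature. The \underline{isoperimetric mass} is
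\be\label{eq:miso}
 \miso\coloneqq\sup_{(E_j)}\ \limsup_{j\to\infty}\ \frac2{\Per(E_j)}\Bigl(|E_j|-\frac{\Per(E_j)^{3/2}}{6\sqrt\pi}\Bigr)\in[-\infty,+\infty],
\ee
where $(E_j)$ runs over the exhaustions of $M$ by compact smooth domains. We put $m_+\coloneqq\max(\miso,0)$. The \underline{energy} of a locally Lipschitz function $\phi$ is $\int|d\phi|^2$.

\begin{definition}\label{def:AF}
An \underline{admissible chart} is a diffeomorphism $x:\Omega\to D$ from an open subset of $M$ onto an open subset of $\R^3$ which, after identifying $\Omega$ with $D$, has the following properties.
\begin{enumerate}
\item \textbf{Exceptional set of finite capacity.} There is a locally Lipschitz function $\chi:D\to[0,1]$ of finite energy, whose support is closed both in $M$ and in $\R^3$, such that the complement of $\{\chi=1\}$ has finite volume both in $M$ and in $\R^3$.
\item \textbf{Uniform ellipticity.} For some $\Lambda\ge1$, one has $\Lambda^{-1}\gE\le g\le\Lambda\gE$ on $D$.
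\item \textbf{Integral decay.} One has $g-\gE\in L^6(D)$, $\del g\in L^2(D)$ and $R_g\in L^1(D)$.
\end{enumerate}
If such a chart exists, $g$ is called \underline{asymptotically flat in the integral sense}.
\end{definition}

Two comments will help to place this definition.
\begin{enumerate}
\item \textbf{Relation with $\dot H^1$ decay.} The tensor $\chi(g-\gE)$, extended by zero, belongs to $\dot H^1(\R^3)$, the space of $L^6$ fields with gradient in $L^2$. When the complements of $\Omega$ and $D$ are compact, we recover the decay condition of~\cite{LeFloch}, with integrable scalar curvature. Every asymptotically flat end in the classical sense is of this type.
\item \textbf{The ADM mass.} We use the dyadic annular average of~\cite{LeFloch}. With $P_i(g)\coloneqq\del_jg_{ij}-\del_ig_{jj}$, we set
\be\label{eq:madm}
 \madm\coloneqq\lim_{t\to\infty}\frac1{16\pi t}\int_{D\cap\{t<|y|<2t\}}P(g)\cdot\frac y{|y|}\,dy .
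\ee
Since $\del g\in L^2$, deleting a set of finite volume from $D$ changes this average by $O(1/t)$.
\end{enumerate}

\paragraph{The main theorem.}

\begin{theorem}[Finite mass and asymptotic flatness]\label{thm:main}
Let $(M,g)$ be orientable, with $R_g\ge0$, with empty or minimal boundary, and with $H_2(M,\del M;\mathbb Z)=0$. Then the following statements hold.
\begin{enumerate}
\item One has $\miso<+\infty$ if and only if $g$ is asymptotically flat in the integral sense. In this case, for every $\eps>0$ there is an admissible chart by harmonic functions in which $|g-\gE|\le\eps$.
\item In every admissible chart, the limit~\eqref{eq:madm} exists and $\madm=\miso$.
\item One has $\miso\ge0$, with equality only for Euclidean space. If $\miso$ is finite, there is a harmonic function $b$ on $M$ with $\min(1,||\nabla b|-1|)\in L^6(M)$ and
\be\label{eq:BKKS}
 \int_{\{\nabla b\ne0\}}\Bigl(\frac{|\nabla^2b|^2}{|\nabla b|}+R_g|\nabla b|\Bigr)\le16\pi\miso .
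\ee
\end{enumerate}
\end{theorem}

\begin{corollary}[Bounded geometry]\label{cor:bounded}
Assume in addition that, outside a compact set, the curvature is bounded and the injectivity radius is bounded below. If $\miso<+\infty$, then the complement of a compact set is diffeomorphic to the exterior of a ball in $\R^3$. In these coordinates $g\to\gE$ uniformly at infinity, $g-\gE\in L^6$, $\del g\in L^2$ and $R_g\in L^1$.
\end{corollary}

In particular, a complete metric on $\R^3$ with bounded geometry and $R_g\ge0$ has finite isoperimetric mass exactly when it is, in suitable coordinates, an $H^1$-tame metric of finite mass in the sense of~\cite{LeFloch}.

\paragraph{The role of the hypotheses.}
The exceptional set cannot be taken compact in general. We choose $\mu_k=2^{-k}$, points $y_k\in\R^3$ with $|y_k|=4^k$, and
\be
 g=u^4\gE,\qquad u(y)\coloneqq1+\sum_{k\ge1}\mu_k\bigl(|y-y_k|^2+\mu_k^3\bigr)^{-1/2}.
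\ee
This metric is complete, and $R_g\ge0$ because $u$ is superharmonic. The ball $\{|y-y_k|\le\mu_k\}$ has $g$-volume of order $\mu_k^{3/2}$ and $g$-perimeter of order $\mu_k^2$. Outside these balls $u$ is bounded, and the $k$-th term has $L^6$ norm and gradient $L^2$ norm $O(\mu_k^{1/2})$. Their complement is therefore an admissible chart, and the mass is finite. On the other hand, the isoperimetric ratio of the balls degenerates, so no neighborhood of infinity is bi-Lipschitz to a Euclidean exterior.

Some topological hypothesis is needed as well. A connected sum of round spheres along the Cayley graph of a hyperbolic surface group carries a one-ended metric of bounded geometry with $R_g>0$. It satisfies a linear isoperimetric inequality, so $\miso=-\infty$. Our hypothesis is the usual one for exterior regions. We do not treat higher dimensions or locally rough metrics.

\subsection{Historical background}
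\paragraph{Mass under weak asymptotics.}
For classical asymptotically flat three-manifolds with $R_g\ge0$, the equality $\miso=\madm$ was proposed by Huisken~\cite{Huisken}. It follows from work of Fan, Shi, and Tam~\cite{FanShiTam}, Jauregui and Lee~\cite{JaureguiLee}, and Chodosh, Eichmair, Shi, and Yu~\cite{CESY}. Benatti, Fogagnolo, and Mazzieri~\cite{BFM2} proved it under $C^1$ decay of order greater than $1/2$. For positivity results concerning the isoperimetric mass, see also Shi~\cite{Shi}, Antonelli, Fogagnolo, Nardulli, and Pozzetta~\cite{AFNP}, and Graf and Hafemann~\cite{GrafHafemann}. Mazurowski and Yao~\cite{MazurowskiYao} defined a mass for continuous metrics by means of harmonic functions, and Benatti and Fogagnolo~\cite{BenattiFogagnolo} identified it with $\miso$ under $C^0$ decay. The distributional theory of~\cite{LeeLeFloch,LeFloch} weakens both regularity and decay. In all of these results an asymptotic model for the end is given, and to our knowledge the implication from finite mass to decay is new, even for metrics that converge uniformly to $\gE$. Bando, Kasue, and Nakajima~\cite{BKN} constructed coordinates at infinity from intrinsic hypotheses, but these include fast decay of the full curvature tensor.

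\paragraph{Ideas used in the proof.}
The monotonicity formula of Section~\ref{sec:green} is due to Agostiniani, Mazzieri, and Oronzio~\cite{AMO}; see also~\cite{Stern,MunteanuWang}, and~\cite{BrayStern} for the boundary term. The comparison of such quantities with the isoperimetric mass through capacity comes from Benatti, Fogagnolo, and Mazzieri~\cite{BFM1}. We need this comparison without any hypothesis at infinity, and uniformly in the pole. The use of $1/G$ as a distance follows Colding~\cite{Colding}, and the use of differences of squared distances as linear functions comes from the theory of Ricci lower bounds~\cite{CheegerColding}. On asymptotically flat manifolds, \eqref{eq:BKKS} is the inequality of Bray, Kazaras, Khuri, and Stern~\cite{BKKS}. Dong and Song~\cite{DongSong} used it to prove that such a manifold with small mass is almost Euclidean outside a small set, a result extended to all dimensions by Wang and Zhang~\cite{WangZhang}. Our excision and counting of sheets in Section~\ref{sec:chart} are modeled on~\cite{DongSong}. There, the harmonic coordinates are supplied by the given asymptotics; here, constructing them is the main task.

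\paragraph{Outline of this paper.}
Section~\ref{sec:isop} converts the mass bound into isoperimetric and Sobolev inequalities. Section~\ref{sec:green} derives the uniform estimates for Green functions. Section~\ref{sec:harmonic} constructs three asymptotically orthonormal harmonic functions, and Section~\ref{sec:chart} shows that they form an admissible chart. Section~\ref{sec:mass} identifies the two masses and completes the proof.

\section{Isoperimetric and Sobolev inequalities at large volume}\label{sec:isop}

\subsection{The isoperimetric inequality associated with the mass}
For a set $E$ of finite volume, we define $r_E$ by $|E|=\frac{4\pi}3r_E^3$. Given $m>0$, we say that $g$ satisfies $(I_m)$ if there is a constant $C_m$ such that
\be\label{eq:Im}
 \Per(E)\ge4\pi r_E^2-4\pi m\,r_E-C_m\qquad\text{for every $E$ of finite volume.}
\ee
It suffices to check this for compact smooth domains. Indeed, the coarea formula gives arbitrarily large geodesic spheres that meet $E$ in arbitrarily small area, and bounded sets can be smoothed.

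\begin{lemma}\label{lem:Im}
If $\miso<+\infty$, then $M$ has infinite volume and $(I_m)$ holds for every $m>m_+$. Conversely, if $M$ has infinite volume and $(I_m)$ holds, then $\miso\le m$.
\end{lemma}
\begin{proof}
A complete manifold of finite volume has an exhaustion whose perimeters tend to zero, so its mass is $+\infty$. For $m>m_+$, there is a compact domain $K$ such that the expression in~\eqref{eq:miso} is at most $m$ for all compact domains containing $K$. Otherwise we could form an exhaustion contradicting~\eqref{eq:miso}. Given a compact domain $E$, we apply this to smoothings of $E\cup K'$, where $K'$ is a fixed domain containing $K$ in its interior. With $4\pi s^2\coloneqq\Per(E)+\Per(K')$, we obtain $r_E^3\le s^3+\frac32ms^2\le(s+m/2)^3$. Hence $s^2\ge r_E^2-mr_E$, which gives~\eqref{eq:Im}.

For the converse, we write $\Per(E_j)=4\pi s_j^2$ and $r_j=r_{E_j}\to\infty$. Then $s_j\ge r_j-m/2-o(1)$, and the expression in~\eqref{eq:miso} equals $2(r_j^3-s_j^3)/(3s_j^2)\le m+o(1)$.
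\end{proof}

\subsection{Capacity and Sobolev estimates}
From here to the end of Section~\ref{sec:chart}, we assume the hypotheses of Theorem~\ref{thm:main} and $\miso<+\infty$. Constants $C,c>0$ may depend on $(M,g)$, but never on the poles or the scales introduced below. We begin with a standard argument of Maz'ya~\cite{Mazya}.

\begin{lemma}\label{lem:capacity}
Let $\phi$ be locally Lipschitz on an open set, and suppose that $v(\tau)\coloneqq|\{\phi>\tau\}|$ is finite for $\tau>s$. Let $\eps>0$ and let $I$ be positive and continuous on $[v(s+\eps),\infty)$. If $\Hcal^2(\{\phi=\tau\})\ge I(v(\tau))$ for almost every $\tau\in(s,s+\eps)$, then
\be
 \eps^2\le\int_{\{s<\phi<s+\eps\}}|d\phi|^2\ \int_{v(s+\eps)}^\infty\frac{dv}{I(v)^2}.
\ee
\end{lemma}
\begin{proof}
We put $e(\tau)=\int_{\{\phi=\tau\}}|d\phi|$. The coarea formula and the Cauchy--Schwarz inequality give $I(v(\tau))^2\le-v'(\tau)e(\tau)$ almost everywhere. We integrate $1\le\sqrt e\,\sqrt{-v'}/I(v)$ in $\tau$ and use the Cauchy--Schwarz inequality again.
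\end{proof}

\begin{lemma}\label{lem:sobolev}
Let $\phi$ be locally Lipschitz on $M$, with $|\{|\phi|>s\}|<\infty$ for every $s>0$. Then
\be
 \int_M\min(|\phi|,1)^6\le C\Bigl(1+\int_M|d\phi|^2\Bigr)^3 .
\ee
\end{lemma}
\begin{proof}
By~\eqref{eq:Im}, there is $v_0$ such that $\Per(E)\ge|E|^{2/3}$ whenever $|E|\ge v_0$. Let $e_k$ be the energy of $\phi$ on $\{2^{-k-1}<|\phi|<2^{-k}\}$. Lemma~\ref{lem:capacity} gives $|\{|\phi|>2^{-k}\}|\le v_0+C2^{6k}e_k^3$. We multiply by $2^{-6k}$ and sum over $k\ge0$.
\end{proof}

The additive constant accounts for regions of bounded volume, such as the balls in the example above, on which we have no control. We will therefore work modulo sets of bounded volume. We also fix a Lipschitz function $\xi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\section{Green functions and estimates uniform in the pole}\label{sec:green}

\subsection{The monotonicity formula on compact domains}
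\paragraph{Choice of the exhaustion.}
Since $H_2(M,\del M;\mathbb Z)=0$, every compact connected two-sided surface with boundary in $\del M$ cuts off a compact domain. We fix an interior point $p$ and a smooth proper function $f\ge0$ with $|df|\le1$. For a large regular value $r$, we consider the component of $\{f\le r\}$ that contains $p$ and $\del M$. It lies in the compact domain $\Omega_r$ cut off by one of its boundary components $S_r\subset\{f=r\}$, for otherwise $M$ would be compact. The domains $\Omega_r$ increase and exhaust $M$.

Let $G_r$ solve $-\Delta G_r=\delta_p$ in $\Omega_r$, with $G_r=0$ on $S_r$ and the Neumann condition on $\del M$. Its regular level sets are connected. Indeed, each component cuts off a compact subdomain of $\Omega_r$, which contains $p$ by the maximum principle. Two components would thus be nested, and $G_r$ would be constant between them.

We fix $m>m_+$. The energy of $G_r$ on $\{0<G_r<\eps\}$ equals $\eps$. We apply Lemma~\ref{lem:capacity} with $\eps=1/(4\pi t)$ and with $I$ given by~\eqref{eq:Im}. If the set $\{4\pi G_r>1/t\}$ has volume $\frac{4\pi}3a^3$ with $a$ large, we find $1/t\le1/a+m/a^2+C_m'/a^3$. Consequently, for every $t>0$,
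\be\label{eq:isocap}
 |\{4\pi G_r>1/t\}|\le\tfrac{4\pi}3t^3+4\pi mt^2+C_m''(1+t).
\ee
As $M$ has infinite volume, Harnack's inequality shows that $G_r$ increases to a finite limit $G_p$. This is the minimal positive Green function, and it is symmetric in its two arguments. We do not know that $G_p$ tends to zero at infinity, and the next lemma replaces this property.

\begin{lemma}\label{lem:hadamard}
There are regular values $r_j\to\infty$ such that $\beta_j\coloneqq\int_{S_{r_j}}|\nabla G_{r_j}|^2\to0$.
\end{lemma}
\begin{proof}
The function $\gamma(r)\coloneqq\lim_{q\to p}(G_r-G_p)(q)$ is nondecreasing and nonpositive. Near a regular value, $S_r$ moves outward with normal speed $1/|df|\ge1$, so Hadamard's variational formula gives $\gamma'(r)\ge\int_{S_r}|\nabla G_r|^2$. The right side is therefore integrable in $r$ near infinity.
\end{proof}

\paragraph{The monotone quantity.}
Given a function $\rho$ for which $1/\rho$ is harmonic, we set
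\be\label{eq:defT}
 w\coloneqq|\nabla\rho|,\qquad T\coloneqq\nabla^2\rho-\rho^{-1}(w^2g-d\rho\otimes d\rho),\qquad\sigma\coloneqq\rho^2/2 .
\ee
Then we have
\be\label{eq:hess}
 \Delta\rho=2w^2/\rho,\qquad\nabla^2\sigma=w^2g+\rho\,T,\qquad|dw|\le|T| .
\ee
For the Euclidean distance to a point, $w=1$ and $T=0$.

\begin{lemma}[after Agostiniani--Mazzieri--Oronzio]\label{lem:AMO}
Let $t_*>0$ and define $\rho:\Omega_r\to[0,t_*]$ by $1/\rho=4\pi G_r+1/t_*$. On the regular level sets $\Sigma_t=\{\rho=t\}$, define $y$ by $\int_{\Sigma_t}w^2=4\pi t^2(1-y(t))$. Then $y$ extends to a locally absolutely continuous function on $(0,t_*]$, and almost everywhere
\be\label{eq:AMO}
 -4\pi t^3\Bigl(\frac yt\Bigr)'\ge\mathcal F(t)\coloneqq\frac12\int_{\{\rho<t,\ w>0\}}\Bigl(\frac{|T|^2}w+R_gw\Bigr).
\ee
\end{lemma}
\begin{proof}
We have $\int_{\Sigma_t}w=4\pi t^2$. We put $\nu=\nabla\rho/w$ and $W(t)=\int_{\Sigma_t}w^2$. Since $|\diver(w\nabla\rho)|\le Cw$ away from the pole, $W$ is locally absolutely continuous, with $W'=\int_{\Sigma_t}\del_\nu w+2W/t$. The flux through $\Sigma_t$ of the field $X\coloneqq\nabla w+(1-w)\nabla\rho/\rho$ is therefore
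\be
 F(t)=W'-3W/t+4\pi t=-4\pi t^3(y/t)' .
\ee
Near the pole, $\rho=d(p,\cdot)+O(d(p,\cdot)^2)$, and this expansion can be differentiated twice. Hence $w$ is Lipschitz there, $w\to1$, and $F(0+)=0$.

On $\{w>0\}$, we denote by $\mathring A$, $H$ and $K$ the trace-free second fundamental form, the mean curvature and the Gauss curvature of the level sets. We have $H=2w/\rho-\del_\nu w/w$, and the Bochner and Gauss formulas give
\[
 \Delta w=w\bigl(\tfrac12|\mathring A|^2+\tfrac34H^2+\tfrac12R_g-K\bigr)+\frac{|\nabla^\top w|^2}w+\frac{4w\,\del_\nu w}\rho-\frac{2w^3}{\rho^2}.
\]
Since $|T|^2=w^2|\mathring A|^2+2|\nabla^\top w|^2+\frac32(\del_\nu w)^2$, it follows that
\be\label{eq:divX}
 \diver X=\frac{w^2}{\rho^2}-Kw+\frac12\Bigl(\frac{|T|^2}w+R_gw\Bigr).
\ee
On $\del M$, with outward normal $n$ and second fundamental form $\mathrm{II}$, the Neumann condition gives $\langle X,n\rangle=-w\,\mathrm{II}(\nu,\nu)$.

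To pass across critical points, we replace $\nabla w$ in $X$ by $\eta(w/\eps)\nabla w$, where $\eta$ increases from $0$ near the origin to $1$ on $[1,\infty)$. The term containing $\eta'$ in the divergence is nonnegative. The Bochner formula and $|dw|\le|\nabla^2\rho|$ show that $\Delta w$ is bounded below on $\{w>0\}$ away from the pole. Fatou's lemma thus gives, for regular values $s<t$,
\[
 F(t)-F(s)\ge\int_{\{s<\rho<t,\ w>0\}}\diver X+\int_{\del M\cap\{s<\rho<t\}}w\,\mathrm{II}(\nu,\nu).
\]
The level sets meet $\del M$ orthogonally. Since $\del M$ is minimal, the geodesic curvature of $\del\Sigma_\tau$ equals $-\mathrm{II}(\nu,\nu)$. By the coarea formula, Sard's theorem and the Gauss--Bonnet theorem, the boundary term and the first two terms of~\eqref{eq:divX} add up to $\int_s^t(4\pi-2\pi\chi(\Sigma_\tau))\,d\tau$. This is nonnegative because $\Sigma_\tau$ is connected. We conclude by letting $s\to0$.
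\end{proof}

\subsection{The uniform estimates}
For an interior point $p$, we put $\rho_p\coloneqq1/(4\pi G_p)$ and write $\rho(p,q)=\rho_p(q)=\rho_q(p)$. We denote by $w_p,T_p,\sigma_p$ the associated quantities~\eqref{eq:defT}. The sets $B_p(t)\coloneqq\{\rho_p<t\}$, which need not be bounded, are called \underline{Green balls}.

\begin{proposition}\label{prop:uniform}
For every interior point $p$ and all $0\le s<t$, one has
\begin{gather}
 \int_{\{w_p>0\}}\Bigl(\frac{|T_p|^2}{w_p}+R_gw_p\Bigr)\le16\pi m_+,\label{eq:U1}\\
 \tfrac{4\pi}3t^3\le|B_p(t)|\le\tfrac{4\pi}3t^3+C(1+t^2),\qquad
 \int_{\{s<\rho_p<t\}}w_p^2\le\tfrac{4\pi}3(t^3-s^3),\label{eq:U2}\\
 \int_{B_p(t)}(w_p-1)^2\le C(1+t^2),\qquad\int_M\min(|w_p-1|,1)^6\le C.\label{eq:U3}
\end{gather}
\end{proposition}
\begin{proof}
We apply Lemma~\ref{lem:AMO} on $\Omega_{r_j}$ with $t_*=t_j\coloneqq(4\pi\beta_j)^{-1/2}\to\infty$, and mark the resulting objects with the index $j$. On the outer boundary $w_j=4\pi t_j^2|\nabla G_{r_j}|$, so this choice gives $y_j(t_j)=0$. Moreover $\rho_j\to\rho_p$ smoothly on compact sets away from $p$. Integrating~\eqref{eq:AMO} from $s$ to $t_j$ shows that $y_j\ge0$ and
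\be
 y_j(s)\ge\frac{\mathcal F_j(t_0)}{8\pi s}\Bigl(1-\frac{s^2}{t_j^2}\Bigr)\qquad(t_0\le s\le t_j).
\ee
By the coarea formula, the integrals of $w_j^2$ and $w_j^3$ over $\{\rho_j<t\}$ are $\frac{4\pi}3t^3$ and $\frac{4\pi}3t^3-4\pi\int_0^ts^2y_j\,ds$. Since $(1-w)^2(1+2w)=1-3w^2+2w^3$, we obtain the identity
\be\label{eq:volid}
 |\{\rho_j<t\}|-\tfrac{4\pi}3t^3=\int_{\{\rho_j<t\}}(1-w_j)^2(1+2w_j)+8\pi\int_0^ts^2y_j(s)\,ds .
\ee
Both terms on the right are nonnegative. By~\eqref{eq:isocap}, the upper limit of the left side as $j\to\infty$ is at most $4\pi mt^2+C_m''(1+t)$. Hence
\[
 \tfrac12(t^2-t_0^2)\limsup_{j\to\infty}\mathcal F_j(t_0)\le4\pi mt^2+C_m''(1+t).
\]
We let $t\to\infty$ and then $m\downarrow m_+$. Fatou's lemma and the arbitrariness of $t_0$ give~\eqref{eq:U1}.

We now fix $m=m_++1$. Fatou's lemma also gives the first bound in~\eqref{eq:U3}, the second bound in~\eqref{eq:U2}, and the upper volume bound. For $t'<t$ and large $j$ we have $\{\rho_j<t'\}\subset B_p(t)$, so~\eqref{eq:volid} gives the lower volume bound.

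Finally, $\phi\coloneqq\min(|w_p-1|,1)$ has energy at most $32\pi m_+$, by~\eqref{eq:hess} and~\eqref{eq:U1}. Since $w_p\phi\le2|w_p-1|$, the functions $\xi(\rho_p/t)\phi$ have uniformly bounded energy for $t\ge1$, and they vanish outside a set of finite volume. We apply Lemma~\ref{lem:sobolev} and let $t\to\infty$.
\end{proof}

\section{Harmonic functions of linear growth}\label{sec:harmonic}

\subsection{A Poincar\'e property of large Green balls}
We say that a sequence of functions $\phi_i$ \underline{converges essentially} to a constant $a$ on sets $B_i$ if, for each $\eps>0$, the volume of $B_i\cap\{|\phi_i-a|>\eps\}$ stays bounded as $i\to\infty$. For example, \eqref{eq:U3} shows that $w_{p_i}\to1$ essentially on $M$ for every sequence of poles.

Large Green balls are almost optimal for~\eqref{eq:Im}, so they cannot be divided into two large pieces by a small interface. This has the following consequence.

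\begin{proposition}\label{prop:poincare}
Let $p_i$ be interior points and let $t_i\to\infty$. Let $\phi_i$ be locally Lipschitz functions on $B_{p_i}(4t_i)$ that are uniformly bounded and have uniformly bounded energy. Then a subsequence converges essentially to a constant on $B_{p_i}(t_i)$.
\end{proposition}
\begin{proof}
We omit the index $i$.

\step1{A relative isoperimetric inequality} By $w_p\le(1+w_p^2)/2$ and~\eqref{eq:U2}, the integral of $w_p$ over $\{3t<\rho_p<4t\}$ is at most $\int_{3t}^{4t}4\pi s^2ds+Ct^2$. There is thus a regular value $s\in(3t,4t)$ for which $B\coloneqq B_p(s)$ satisfies
\[
 \Per(B)\le4\pi s^2+Ct\le(36\pi)^{1/3}|B|^{2/3}+Ct .
\]
Suppose that $E=B\cap\{\phi>\tau\}$ has $|E|\le|B|/2$. We apply~\eqref{eq:Im} to $E$ and to $B\setminus E$. For almost every such $\tau$ this gives
\be
 2\Hcal^2(B\cap\{\phi=\tau\})\ge(36\pi)^{1/3}\bigl(|E|^{2/3}+|B\setminus E|^{2/3}-|B|^{2/3}\bigr)-Ct\ge c|E|^{2/3}-Ct .
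\ee
The right side is at least $\frac c2|E|^{2/3}$ when $|E|\ge Ct^{3/2}$. Let $a$ be a median of $\phi$ on $B$, and let $Z\coloneqq B\cap\{|\phi-a|>\eps/2\}$. Lemma~\ref{lem:capacity}, applied to $\pm\phi$ on $B$, gives $|Z|\le Ct^{3/2}+C\eps^{-6}$.

\step2{Improvement to bounded volume} We consider
$\psi\coloneqq\xi(\rho_p/t)\min\bigl(1,(2|\phi-a|/\eps-1)_+\bigr)$,
which vanishes outside $Z$. By~\eqref{eq:U3}, its energy is at most
\[
 C\eps^{-2}+Ct^{-2}\int_Zw_p^2\le C\eps^{-2}+Ct^{-2}\Bigl(|Z|+\int_B(w_p-1)^2\Bigr)\le C(\eps).
\]
Since $\psi=1$ on $B_p(t)\cap\{|\phi-a|>\eps\}$, Lemma~\ref{lem:sobolev} bounds the volume of this set independently of $i$. It remains to choose a subsequence along which the medians converge.
\end{proof}

\subsection{Three independent directions}
We fix an interior point $o$ for the rest of the paper.

\begin{lemma}[Poles at infinity]\label{lem:busemann}
If $\rho(o,p_i)\to\infty$, a subsequence of $\rho_{p_i}-\rho_{p_i}(o)$ converges smoothly on compact sets to a harmonic function $b$. This function satisfies the Neumann condition on $\del M$, and
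\be\label{eq:b}
 \int_{\{\nabla b\ne0\}}\Bigl(\frac{|\nabla^2b|^2}{|\nabla b|}+R_g|\nabla b|\Bigr)\le16\pi m_+,\qquad\int_M\min(||\nabla b|-1|,1)^6\le C .
\ee
\end{lemma}
\begin{proof}
The poles leave every compact set. By~\eqref{eq:U1} the functions $\sqrt{1+w_{p_i}}$ have bounded energy, and by~\eqref{eq:U3} the sets $\{w_{p_i}\ge2\}$ have bounded volume. The Poincar\'e inequality on large compact connected domains therefore bounds $w_{p_i}$ in $L^1_{\rm loc}$. We put $\ell_i=\rho_{p_i}(o)$ and $h_i=4\pi\ell_i^2(G_{p_i}(o)-G_{p_i})$. Then $h_i$ is harmonic away from $p_i$, it vanishes at $o$, and $\nabla h_i=(\ell_i/\rho_{p_i})^2\nabla\rho_{p_i}$. By Harnack's inequality, $\nabla h_i$ is bounded in $L^1_{\rm loc}$, so a subsequence of $h_i$ converges smoothly on compact sets to some $b$. Since $\rho_{p_i}-\ell_i=h_i/(1-h_i/\ell_i)$, this function has the same limit, and $T_{p_i}\to\nabla^2b$. Fatou's lemma gives~\eqref{eq:b}.
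\end{proof}

The difficulty is to choose the poles so that the limits point in three independent directions.

\begin{proposition}\label{prop:three}
There is a map $x=(x^1,x^2,x^3):M\to\R^3$, whose components are linear combinations of functions given by Lemma~\ref{lem:busemann}, such that the Gram matrix $\Gamma^{ab}\coloneqq\langle\nabla x^a,\nabla x^b\rangle$ satisfies
\be\label{eq:gram}
 |\{|\Gamma-I|>\eps\}|<\infty\quad\text{for all }\eps>0,\qquad\int_{\{|\Gamma-I|<1/2\}}|\nabla^2x|^2<\infty .
\ee
\end{proposition}
\begin{proof}
We let $L\to\infty$ along a sequence and pass to subsequences without comment. All poles $p$ below depend on $L$ and satisfy $L/2<\rho(o,p)<L$.

\step1{Almost parallel vector fields} We put $f_p\coloneqq\sigma_p-\sigma_o$. By~\eqref{eq:hess},
\be\label{eq:hessf}
 \nabla^2f_p=(w_p^2-w_o^2)g+\rho_pT_p-\rho_oT_o .
\ee
We choose a Lipschitz function $0\le\eta\le1$, equal to $1$ on $[1/2,3/2]$ and supported in $[1/4,2]$, and we define
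\be
 Y_p\coloneqq\eta(w_p)\,\eta(w_o)\,\frac{\nabla f_p}{N_p},\qquad N_p\coloneqq\max\bigl(L,\tfrac12|\nabla f_p|\bigr).
\ee
Thus $|Y_p|\le2$. Where $\eta(w_p)\eta(w_o)\ne0$, the relation $\nabla f_p=\rho_p\nabla\rho_p-\rho_o\nabla\rho_o$ gives $\rho_p\le4|\nabla f_p|+8\rho_o$, and also the inequality with $o$ and $p$ exchanged. On the part of $B'\coloneqq B_o(16L)\cup B_p(16L)$ where this product is nonzero, both $\rho_o$ and $\rho_p$ are therefore at most $CN_p$, and~\eqref{eq:hessf} yields
\[
 |\nabla Y_p|\le C\bigl(|T_p|+|T_o|+L^{-1}|w_p-1|+L^{-1}|w_o-1|\bigr).
\]
Here $w_p,w_o\le2$. The first two terms are bounded in $L^2$ by~\eqref{eq:U1}. So are the last two, by H\"older's inequality, the $L^6$ bound in~\eqref{eq:U3} and $|B'|\le CL^3$. Hence
\be\label{eq:Yenergy}
 \int_{B'}|\nabla Y_p|^2\le C .
\ee

\step2{The length of $Y_p$} We may assume that $\rho(o,p)/L\to\lambda\in[1/2,1]$ and that Lemma~\ref{lem:busemann} applies with limit $b$. Then
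\be\label{eq:loclim}
 \nabla f_p/L\to\lambda\nabla b,\qquad w_p\to|\nabla b|\qquad\text{uniformly on compact sets.}
\ee
By~\eqref{eq:Yenergy} and Proposition~\ref{prop:poincare}, $|Y_p|$ converges essentially to a constant on $B_o(4L)$. This ball eventually contains any given compact set, whose volume may be taken arbitrarily large. Since $w_p$ and $w_o$ are close to $1$ outside sets of bounded volume, \eqref{eq:loclim} shows that the constant is $\lambda$.

As $\lambda<2$, neither truncation is active on $B_o(4L)$ outside a set of bounded volume, so there $Y_p=\nabla f_p/L$. From $|\rho_pw_p-\rho_ow_o|\le|\nabla f_p|$ we deduce that $|\rho_p-\rho_o|\le2L$ on $B_o(4L)$ outside a set of bounded volume. In particular, $B_p(3L)$ contains $B_o(L)$ up to bounded volume.

Proposition~\ref{prop:poincare} also applies to $|Y_p|$ on $B_p(3L)$, and by this inclusion the limit is again $\lambda$. The same argument gives $|\rho_p-\rho_o|\le2L$ on $B_p(3L)$ outside a set of bounded volume. Therefore
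\be\label{eq:incl}
 |B_p(L)\setminus B_o(4L)|\quad\text{is bounded.}
\ee

\step3{Choice of many separated poles} We fix a small $\alpha>0$. For an interior point $q$, we set
\[
 Q(q)\coloneqq\bigl\{p:\ |B_q(\alpha L)\cap B_p(3\alpha L)|\ge\tfrac12|B_q(\alpha L)|\bigr\}.
\]
By Fubini's theorem and the symmetry of $\rho$,
\[
 \tfrac12|B_q(\alpha L)|\,|Q(q)|\le\int_{B_q(\alpha L)}|B_z(3\alpha L)|\,dv_g(z).
\]
For large $L$, \eqref{eq:U2} gives $|Q(q)|\le300(\alpha L)^3$, whereas the shell $\{L/2<\rho_o<L\}$ has volume at least $3L^3$. We can therefore choose, one after another, $J\coloneqq\lfloor\alpha^{-3}/100\rfloor$ poles $p_1,\dots,p_J$ in this shell such that $p_k\notin Q(p_j)$ for $j<k$.

By~\eqref{eq:Yenergy} and Proposition~\ref{prop:poincare}, each $\langle Y_{p_j},Y_{p_k}\rangle$ converges essentially on $B_o(4L)$ to a constant $\gamma_{jk}$. The matrix $\gamma$ is a limit of Gram matrices of vectors in three-dimensional spaces. Hence $\gamma_{jk}=v_j\cdot v_k$ for some $v_1,\dots,v_J\in\R^3$, and $|v_j|\le1$ by Step~2.

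Let $j<k$. The set $B_{p_j}(\alpha L)\setminus B_{p_k}(3\alpha L)$ has volume at least $2(\alpha L)^3$, and by~\eqref{eq:incl} it lies in $B_o(4L)$ up to bounded volume. On this set, outside a subset of bounded volume,
\[
 |Y_{p_k}-Y_{p_j}|=L^{-1}|\nabla\sigma_{p_k}-\nabla\sigma_{p_j}|\ge L^{-1}(\rho_{p_k}w_{p_k}-\rho_{p_j}w_{p_j})\ge\alpha .
\]
It follows that $|v_j-v_k|\ge\alpha$. An $\alpha$-separated subset of a unit disk has at most $9\alpha^{-2}$ points. For small $\alpha$ we have $J>9\alpha^{-2}$, so the vectors $v_j$ span $\R^3$.

\step4{Passage to the limit} After relabeling, $v_1,v_2,v_3$ are independent. Let $\lambda_j$ and $b_j$ be the corresponding limits in~\eqref{eq:loclim}. For each $\eps>0$, the functions $L^{-2}\langle\nabla f_{p_j},\nabla f_{p_k}\rangle$ are within $\eps$ of $\gamma_{jk}$ on $B_o(4L)$ outside a set of bounded volume. By~\eqref{eq:loclim}, the set where $|\lambda_j\lambda_k\langle\nabla b_j,\nabla b_k\rangle-\gamma_{jk}|>\eps$ meets every compact set in a volume bounded independently of that set. It thus has finite volume. An invertible linear transformation of $(b_1,b_2,b_3)$ now gives $x$ with the first property in~\eqref{eq:gram}. On $\{|\Gamma-I|<1/2\}$ the gradients $\nabla b_j$ are bounded and nonzero, so the second property follows from~\eqref{eq:b}.
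\end{proof}

\section{The chart at infinity}\label{sec:chart}

\subsection{Injectivity outside a set of finite capacity}

\begin{proposition}\label{prop:chart}
For every sufficiently small $\eps>0$, the map $x$ of Proposition~\ref{prop:three} restricts to an admissible chart on which $|\Gamma-I|\le3\eps$.
\end{proposition}
\begin{proof}
We write $\rho,w,T,\sigma$ for the quantities with pole $o$, and we put
\[
 \Theta_1\coloneqq\min\bigl(|\Gamma-I|+|w-1|,\tfrac14\bigr),\qquad\kappa\coloneqq\min(1,2-8\Theta_1).
\]
On $\{\kappa>0\}$ the tensors $T$ and $\nabla^2x$ are square integrable. Thus $\Theta_1$ and $\kappa$ have finite energy, and $\Theta_1\in L^6$ by~\eqref{eq:U3}, \eqref{eq:gram} and Lemma~\ref{lem:sobolev}.

\step1{Comparison of $|x|$ with $\rho$} The functions $U^a\coloneqq\langle\nabla\sigma,\nabla x^a\rangle-x^a$ satisfy, by~\eqref{eq:hess},
\be\label{eq:dU}
 |dU|\le C\bigl(|w-1|+\rho|T|+\rho|\nabla^2x|\bigr)\qquad\text{on }\{\kappa>0\}.
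\ee
Hence $\kappa\min(1,|U|/t)$ has energy bounded independently of $t\ge1$ on $B_o(4t)$. It tends to zero on compact sets as $t\to\infty$. By Proposition~\ref{prop:poincare}, it converges essentially to zero on $B_o(t)$.

We put $\psi\coloneqq\kappa\min(1,|U|/(1+\rho))$. We have just shown that $\{\psi>\eps/2\}$ meets the shells $\{2^k\le\rho<2^{k+1}\}$ in sets of uniformly bounded volume. So $(1+\rho)^{-1}$ is square integrable on $\{\psi>\eps/2\}$. By~\eqref{eq:dU},
\[
 |d\psi|\le|d\kappa|+C\bigl(|T|+|\nabla^2x|+(1+\rho)^{-1}\bigr)\qquad\text{on }\{\kappa>0\}.
\]
It follows that $(\psi-\eps/2)_+$ has finite energy, and that its products with $\xi(\rho/t)$ have uniformly bounded energy for $t\ge1$. Lemma~\ref{lem:sobolev} gives $(\psi-\eps/2)_+\in L^6$. In particular, $|\{\psi>\eps\}|<\infty$.

\step2{Properness} We choose a compact exhaustion $(K_k)$ such that $\int_{B_o(k+1)\setminus K_k}(1+w^2)\le2^{-k}$, which is possible by~\eqref{eq:U2}, and we set
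\[
 \zeta\coloneqq\max_{k\ge1}\ \min\bigl(1,(k+1-\rho)_+\bigr)\,\min\bigl(1,d(\cdot,K_k)\bigr).
\]
This function is locally Lipschitz, has finite energy, and vanishes outside a set of finite volume. Each set $\{\zeta<1,\ \rho\le k\}$ is relatively compact.

We now define $\Theta\coloneqq\max(\Theta_1,\psi,\zeta)$. The set $\{\Theta>\eps\}$ has finite volume, and $\Theta$ has finite energy on it. The closed set $\{\Theta\le3\eps\}$ does not meet $\del M$, where $\Gamma$ is singular. On this set $x$ is a local diffeomorphism and $\kappa=1$. Moreover, the vector with components $\langle\nabla\sigma,\nabla x^a\rangle$ has length $\rho\,(1+O(\eps))$ there, so
\be\label{eq:xrho}
 \bigl||x|-\rho\bigr|\le C_0\,\eps(1+\rho)\qquad\text{on }\{\Theta\le3\eps\},
\ee
with an absolute constant $C_0$. Hence $x$ is proper on $\{\Theta\le3\eps\}$.

\step3{Counting sheets} By the coarea formula, there is $\lambda\in(2\eps,3\eps)$ with $\Hcal^2(\{\Theta=\lambda\})<\infty$. We put $\Omega'=\{\Theta<\lambda\}$ and $S=x(\{\Theta=\lambda\})$, a closed null set. For $y\in\R^3$, we let $N(y)$ be the number of preimages of $y$ in $\Omega'$. By properness, $N$ is locally bounded, and it is locally constant outside $S$.

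For a compactly supported smooth vector field $Z$ on $\R^3$, the area formula and Stokes' theorem on $\Omega'$ give $|\int N\diver Z\,dy|\le C\|Z\|_\infty\Hcal^2(\{\Theta=\lambda\})$. Thus $N$ has finite total variation on $\R^3$. The Sobolev inequality for such functions gives $N-k\in L^{3/2}$ for a constant $k$, which must be an integer. By the area formula, \eqref{eq:U2}, \eqref{eq:xrho} and $|M\setminus\Omega'|<\infty$, the average of $N$ over a large ball centered at the origin is $1+O(\eps)$. For small $\eps$ we conclude that $k=1$. Since $N$ is integer-valued, $N-1\in L^1$.

We define $D\coloneqq\{y\notin S:N(y)=1\}$ and $\Omega\coloneqq\Omega'\cap x^{-1}(D)$. These sets are open and $x:\Omega\to D$ is a diffeomorphism. Their complements have finite volume, because $|\{N\ne1\}|$ and $\int_{\{N\ge2\}}N$ are finite. In this chart the metric is $\Gamma^{-1}$, so it is uniformly elliptic, $|g-\gE|\le C\Theta_1\in L^6$, and $|\del g|\le C|\nabla^2x|\in L^2$. Since $w\ge1/2$ on $\Omega$, \eqref{eq:U1} gives $R_g\in L^1(\Omega)$.

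\step4{The cutoff} We choose a Lipschitz function $0\le\theta\le1$, compactly supported in $(2\eps,3\eps)$ and equal to $1$ near $\lambda$. We let $z(y)$ be the maximum of $\theta\circ\Theta$ over $x^{-1}(y)$, with $z(y)=0$ if this set is empty. By properness, $z$ is locally the maximum of finitely many functions, each obtained by composing $\theta\circ\Theta$ with a local inverse of $x$. It is therefore locally Lipschitz and equal to $1$ near $S$. By the area formula, it has finite energy and vanishes outside a set of finite volume.

We put $\chi\coloneqq(1-z)\mathbf 1_D$. Its support in $\R^3$ is contained in $D$. The preimage of this support in $\Omega$ equals its preimage in $\{\Theta\le\lambda\}$, and is thus closed in $M$. Hence $\chi$ has all the properties required in Definition~\ref{def:AF}.
\end{proof}

\subsection{Bounded geometry}
\begin{proof}[Proof of Corollary~\ref{cor:bounded}]
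Let $b$ be one of the functions from Lemma~\ref{lem:busemann}. By~\eqref{eq:b}, $\sqrt{1+|\nabla b|}$ has finite energy and $\{|\nabla b|>2\}$ has finite volume. On balls of a fixed small radius far out in $M$, the Poincar\'e inequality therefore bounds $\nabla b$ in $L^1$. Elliptic estimates in harmonic charts then give a uniform H\"older bound for $\nabla b$. So $\Gamma$ is uniformly continuous, and~\eqref{eq:gram} implies $\Gamma\to I$ at infinity.

By completeness, if $q$ lies outside a large compact set and $|x(q)-y|<1$, then $x$ has a local inverse on the unit ball centered at $y$ whose image contains $q$. We call this image a sheet. Distinct sheets over the same ball are disjoint. Since $|M\setminus\Omega|<\infty$, a sheet that is far enough out has at least $99\%$ of its volume in $\Omega$. As $x$ is injective on $\Omega$, there is at most one such sheet over each ball. It follows that $x$ is proper, and that it is injective outside a compact set.

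Over the exterior of a large ball, $x$ is thus a proper injective local diffeomorphism, hence a diffeomorphism onto this exterior. The decay properties follow as in Step~3 above, with $R_g\in L^1$ obtained from~\eqref{eq:b} and $|\nabla b|\to1$.
\end{proof}

\section{Identification of the ADM mass and rigidity}\label{sec:mass}

\subsection{Large isoperimetric sets in an admissible chart}
The next result uses no assumption on the topology or on the sign of the curvature. We rely on the strong quantitative isoperimetric inequality of Fusco and Julin~\cite{FuscoJulin}, which reads as follows in $\R^3$. If $E$ has volume $\frac{4\pi}3L^3$ and outer normal $\nu$, then there is a point $z$ such that, with $r=|y-z|$ and $e=(y-z)/r$,
\be\label{eq:FJ}
 \beta\coloneqq\frac12\int_{\del E}|\nu-e|^2\le C\mathcal D,\qquad\mathcal D\coloneqq\Per_{\gE}(E)-4\pi L^2,
\ee
where $C$ is an absolute constant.

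\begin{proposition}\label{prop:equal}
In an admissible chart the limit~\eqref{eq:madm} exists and is finite, and $m_+=\max(\madm,0)$.
\end{proposition}
\begin{proof}
\step1{Reduction to $\R^3$} We fix a small absolute constant $\eps>0$. After multiplying $\chi$ by a cutoff in $|g-\gE|$, we may assume that $|g-\gE|\le\eps$ on its support. We put $\chi_1=\min(1,2\chi)$ and $h\coloneqq\chi_1(g-\gE)\in\dot H^1(\R^3)$, and we consider the metric $\tilde g=\gE+h$ on $\R^3$.

For some $\lambda\in(1/2,1)$, the set $D'=\{\chi>\lambda\}$ has finite perimeter and a complement of finite volume, both in $M$ and in $\R^3$, and $\tilde g=g$ near its closure. Intersecting a set with $D'$ changes its volume by $O(1)$ and increases its perimeter by at most $O(1)$. Hence $(I_m)$ holds for $g$ if and only if it holds for $\tilde g$. The averages in~\eqref{eq:madm} for $g$ and $\tilde g$ differ by $O(1/t)$.

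\step2{Decomposition of the ADM expression} In coordinates, $R_g\sqrt{\det g}=\diver\mathcal V+O(|\del g|^2)$, where $\mathcal V=P(g)+O(|g-\gE||\del g|)$. The field $V\coloneqq\chi_1\mathcal V$ is locally Lipschitz and belongs to $L^2(\R^3)$, and $q\coloneqq\diver V$ belongs to $L^1(\R^3)$. Moreover $P(h)-V\in L^1+L^{3/2}$, since $d\chi_1$ and $\del g$ are integrable on $\{0<\chi_1<1\}$.

The Hodge decomposition gives $V=\nabla\Phi+\curl A_0$, where $\Phi$ is the Newtonian potential with $\Delta\Phi=q$, and $A_0\in\dot H^1\cap C^1$. Let $A$ be the radial truncation of $A_0$ at height $\eps$. It differs from $A_0$ on a set of finite volume, so $\curl(A_0-A)\in L^1$. We have obtained
\be\label{eq:decomp}
 P(h)=\nabla\Phi+\curl A+a,\qquad A\in\dot H^1,\quad|A|\le\eps,\quad a\in L^1+L^{3/2}.
\ee
Uniformly over sets $E$ of volume $O(L^3)$, as $L\to\infty$,
\be\label{eq:small}
 \int_E|a|=o(L),\qquad\int_E(|h|^2+|A|^2)=o(L^2),\qquad\int_E|\nabla\Phi|\le C\|q\|_1|E|^{1/3}.
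\ee
The first two estimates follow by splitting each function into an integrable part and a part of small norm. The last one follows from $\int_E|y-y'|^{-2}dy\le C|E|^{1/3}$. A curl has zero flux through spheres, so~\eqref{eq:decomp} shows that the limit~\eqref{eq:madm} exists and that $16\pi\madm=\int q$.

\step3{Linearization} Let $E$ be a compact smooth domain of Euclidean volume $\frac{4\pi}3L^3$. We choose $z$ as in~\eqref{eq:FJ} and put $B=\{r<L\}$. All integrals below are Euclidean. We write $\mathcal O$ for quantities bounded by $C\eps\beta+o(L)$, where $C$ is absolute and $o(L)$ is uniform in $E$. Since $\diver e=2/r$,
\be\label{eq:beta}
 \beta=\mathcal D+2\int_{E\triangle B}\Bigl|\frac1r-\frac1L\Bigr| .
\ee
For $k=h$ or $k=A$, the divergence theorem, \eqref{eq:small} and Hardy's inequality give
\[
 \int_{\del E}|k|^2=\int_E\diver(|k|^2e)+\frac12\int_{\del E}|k|^2|\nu-e|^2\le o(L)+\eps^2\beta .
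\]
Therefore
\be\label{eq:trace}
 \int_{\del E}\bigl(|k|^2+|k||\nu-e|\bigr)=\mathcal O .
\ee
The area element of $\tilde g$ is $1+\frac12(\tr h-h(\nu,\nu))+O(|h|^2)$, and its volume element is $1+\frac12\tr h+O(|h|^2)$. We write the $\tilde g$-volume of $E$ as $\frac{4\pi}3\tilde r^3$. By~\eqref{eq:small}, $\tilde r=L+o(L^{1/2})$ and $4\pi\tilde r^2=4\pi L^2+L^{-1}\int_E\tr h+o(L)$. Together with~\eqref{eq:trace}, this gives
\be\label{eq:lin}
 \Per_{\tilde g}(E)-4\pi\tilde r^2=\mathcal D+\mathcal L(E)+\mathcal O,
\ee
where
\be\label{eq:L}
 \mathcal L(E)\coloneqq\frac12\int_{\del E}\bigl((\tr h)e-he\bigr)\cdot\nu-\frac1L\int_E\tr h
 =\frac12\int_E\Bigl(-P(h)\cdot e+\frac{\tr h+h(e,e)}r-\frac{2\tr h}L\Bigr).
\ee

\step4{Replacement of $E$ by $B$} We claim that $\mathcal L(E)-\mathcal L(B)=\mathcal O$, and we insert~\eqref{eq:decomp} into~\eqref{eq:L}. The term $a$ contributes $o(L)$. Since $e\cdot\curl A=\diver(A\times e)$, the curl term vanishes for $B$. For $E$ it is a multiple of $\int_{\del E}(A\times e)\cdot(\nu-e)$, which is $\mathcal O$ by~\eqref{eq:trace}.

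Next, we separate the points with $|r-L|\le\min(\sqrt\beta,L)$ from the others. By~\eqref{eq:beta}, we find $|E\triangle B|\le C(L^2\sqrt\beta+L\beta)$. By~\eqref{eq:small} and Young's inequality, the term $\nabla\Phi$ contributes at most $\eps\beta+O(L^{4/5})$.

It remains to bound $\int_{E\triangle B}|h|(1/r+1/L)$. Outside the shell $\mathcal S=\{L/2<r<2L\}$ we have $1/r+1/L\le3|1/r-1/L|$, so this part is at most $C\eps\beta$. For a unit vector $\omega$, let $h^*(\omega)$ be the supremum of $|h|$ on the ray from $z$ in direction $\omega$ within $\mathcal S$. Let $\ell(\omega)$ be the length of the intersection of this ray with $\mathcal S\cap(E\triangle B)$. Integration along rays gives
\[
 \int_{S^2}(h^*)^2\le\frac C{L^2}\int_{\mathcal S}\Bigl(|h||\del h|+\frac{|h|^2}L\Bigr)=o(L^{-1}),\qquad
 \int_{S^2}\ell^2\le\frac C{L^2}\int_{\mathcal S\cap(E\triangle B)}|r-L|\le C\beta .
\]
The part in $\mathcal S$ is thus at most $CL\int_{S^2}h^*\ell\le o(L^{1/2})\sqrt\beta=\mathcal O$. This proves the claim.

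\step5{The ball} Integration by parts gives $\int_Br\,P(h)\cdot e=-2L\,\mathcal L(B)$. By~\eqref{eq:decomp}, \eqref{eq:small} and a second integration by parts,
\be
 \mathcal L(B)=-\frac L4\int\Bigl(1-\frac{r^2}{L^2}\Bigr)_+q+o(L)=-4\pi\madm L\Bigl(1-\frac{|z|^2}{L^2}\Bigr)_++o(L).
\ee
The last step uses $q\in L^1$ and the fact that the weight is bounded and $(2/L)$-Lipschitz.

We fix $\eps$ so small that, by~\eqref{eq:FJ}, all terms $C\eps\beta$ are absorbed by $\mathcal D$. Then~\eqref{eq:lin} gives
\[
 \Per_{\tilde g}(E)\ge4\pi\tilde r^2-4\pi\max(\madm,0)\,\tilde r-o(\tilde r).
\]
So $(I_m)$ holds for every $m>\max(\madm,0)$. For balls centered at the origin we may take $z=0$ and $\beta=\mathcal D=0$, and then $\Per_{\tilde g}(E)=4\pi\tilde r^2-4\pi\madm\tilde r+o(\tilde r)$. So $(I_m)$ fails for $0<m<\madm$. Lemma~\ref{lem:Im} completes the proof.
\end{proof}

\subsection{The Euclidean case}
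\begin{lemma}\label{lem:flat}
If $(M,g)$ is Euclidean space, then $\madm=0$ in every admissible chart.
\end{lemma}
\begin{proof}
Let $K$ be the differential of $x^{-1}:D\to\R^3$, so that $g=K^tK$. Then $K$ is bounded, and $|\del K|\le C|\del g|$ by the transformation law of the Christoffel symbols. The field $\chi K$ is bounded and has finite energy on $\R^3$, so $\chi K-K_\infty\in L^6$ for a constant matrix $K_\infty$. Since $K^tK-I\in L^6(D)$, this matrix is orthogonal. After an isometry of $M$ we may take $K_\infty=I$.

We put $H=K-I\in L^6(D)$. As $\del_kH_{ij}$ is symmetric in $j$ and $k$, we have $P_i(g)=\del_j(H_{ij}-H_{ji})+O(|H||\del H|)$. Hence $\chi P_i(g)$ differs from $\del_j(\chi(H_{ij}-H_{ji}))$ by an element of $L^1+L^{3/2}$. The latter field is divergence-free on $\R^3$, and the remainder does not contribute to~\eqref{eq:madm}.
\end{proof}

\subsection{Proof of the main theorem}
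\paragraph{The equivalence.}
If $\miso<+\infty$, Proposition~\ref{prop:chart} gives admissible charts by harmonic functions in which $g=\Gamma^{-1}$ is as close to $\gE$ as we wish. Conversely, Proposition~\ref{prop:equal} shows that the existence of an admissible chart implies $\miso<+\infty$. This proves the first statement of Theorem~\ref{thm:main}.

\paragraph{Positivity and rigidity.}
Suppose that $\miso\le0$, so that $m_+=0$. By~\eqref{eq:b}, each function $b$ from Lemma~\ref{lem:busemann} has vanishing Hessian on the nonempty open set $\{\nabla b\ne0\}$. Then $|\nabla b|$ is locally constant on this set, which is therefore closed and equal to $M$. Thus $\nabla^2x=0$, and $\Gamma=I$ by~\eqref{eq:gram}. The Neumann condition makes $\Gamma$ singular on $\del M$, so $\del M$ is empty. The map $x$ is a local isometry from a complete connected manifold to $\R^3$, hence an isometry.

Euclidean space has $\miso=0$. It follows that $\miso\ge0$ in all cases, with equality only for Euclidean space. Inequality~\eqref{eq:BKKS} is now~\eqref{eq:b}, and the third statement is proved.

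\paragraph{Equality of the masses.}
If $\miso>0$, Proposition~\ref{prop:equal} gives $\madm=\miso$ in every admissible chart. If $\miso=0$, the manifold is Euclidean and Lemma~\ref{lem:flat} gives $\madm=0$. This proves the second statement, and Theorem~\ref{thm:main} follows.\qed

\end{document}
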